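# Symmetry enrichment and parametrized families in string-net phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional symmetry-enriched phase is determined, up to stacking with a symmetry-protected phase, by the action of the symmetry on its anyons. The result holds for every finite on-site symmetry and every gapped almost local Hamiltonian in the phase of a Levin–Wen model. Neither commutativity nor periodicity is assumed. More generally, a symmetric family over a compact manifold is determined modulo invertible families by its bundle of anyon theories. It follows that, modulo invertible families, the fundamental group of the phase is the group of braided autoequivalences, its second homotopy group embeds in the group of abelian anyons, and its higher homotopy groups vanish.

## 1. Introduction

Barkeshli, Bonderson, Cheng and Wang [BBCW] proposed a classification of two-dimensional topological orders enriched by a finite on-site symmetry $G$. It has three layers: the permutation of the anyons, the fractionalization of the symmetry, and a last layer that is changed by stacking with a symmetry-protected topological (SPT) phase. The first two layers together form an action of $G$ on the braided category of anyons. The proposal thus predicts that this action is a complete invariant of symmetric gapped Hamiltonians modulo SPT phases.

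A parallel conjecture, originating in [Kit, Appendix F] and formulated in [AWH, HW], describes the homotopy groups of a topologically ordered phase by the automorphisms of its anyon theory. The following work is closest to ours.

1. The algebraic classification rests on the extension theory of [ENO10]. Exactly solvable symmetric models are constructed in [HBFL, CGJQ].
2. Anyon theories and symmetry actions on them are constructed rigorously in [Oga, KVW]. The anyons of Levin–Wen models are determined in [BK1, BK2].
3. Nontrivial families in topologically ordered phases are constructed in [AWH, OAT]. The circuits behind such loops also appear in [LVSV].
4. Completeness is known for two-dimensional SPT states that have symmetric entanglers [BDDC]. Without symmetry, states satisfying exact entanglement bootstrap axioms and having a gapped boundary are mapped to string-nets in [KR].
5. For invertible systems, Kubota [Kub] constructs an $\Omega$-spectrum describing families and symmetries.

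We know of no published proof of either completeness statement for general gapped Hamiltonians in a phase with nontrivial anyons.

### 1.1. Classification modulo invertible phases

Fix a unitary fusion category $\mathcal C$ and put $\mathcal B=Z(\mathcal C)$. A gapped Hamiltonian is *of type $\mathcal C$* if, after forgetting any symmetry, it is stably homotopic to the Levin–Wen Hamiltonian of $\mathcal C$ [LW]. Type $\mathrm{Vec}$ is the trivial phase. We write $\simeq$ for stable homotopy through symmetric gapped Hamiltonians and $\boxtimes$ for stacking.

**Theorem 1.** *Let $H,H'$ be $G$-symmetric gapped Hamiltonians of type $\mathcal C$. Their actions of $G$ on $\mathcal B$ are equivalent if and only if $H\simeq H'\boxtimes\chi$ for a $G$-symmetric Hamiltonian $\chi$ in the trivial phase, that is, for an SPT Hamiltonian.*

This is the case $M=\mathrm{pt}$ of the next theorem. Let $\mathcal G$ be the 2-group of unitary braided autoequivalences of $\mathcal B$. In Section 3 we assign to a symmetric family over $M$ its *anyon class* in $[M\times BG,B\mathcal G]$.

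**Theorem 2.** *Let $H,H'$ be smooth families of $G$-symmetric gapped Hamiltonians of type $\mathcal C$ over a compact manifold $M$. Their anyon classes agree if and only if $H\simeq H'\boxtimes\chi$ for a smooth $G$-symmetric family $\chi$ in the trivial phase. Every such $\chi$ is invertible as a symmetric family.*

The starting point of the proof is the adiabatic interpolation of [Kub, §2.4]. There, a homotopy is turned into a domain wall by truncating its adiabatic generator, and a trivial region is split off by partially evaluating the Hamiltonian in a state. Three changes are needed when the background has anyons.

*(1) Many interpolations at once.* The two ground states are related by adiabatic evolutions, but these are neither symmetric nor defined over all of $M$. We apply different evolutions in different cells of the plane, choosing among them in superposition. This resembles the decorated domain walls of [CLV] and the group-valued ancillas of [SS].

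*(2) Opening the walls.* The Eilenberg swindle of [Kub] is unavailable, since the background cannot be cancelled. Instead we open a channel through each wall that transmits all anyons unchanged. The anyon class is the obstruction to doing so consistently. The tools are symmetry localization [BBCW], which we prove in the form needed, and operator cleaning [BKK, BPT].

*(3) Exactness.* The resulting circuit converts one ground state into the other only approximately, and it leaves its ancillas entangled. Partial evaluation and gap stability remove the error. The ancillas then carry $\chi$.

### 1.2. Homotopy groups

Let $\mathcal X$ and $\mathcal X_0$ be the stabilized spaces of gapped Hamiltonians without symmetry, based at the Levin–Wen and the trivial Hamiltonian respectively. Stacking maps $\mathcal X_0$ to $\mathcal X$.

**Theorem 3.** *The cokernel of $\pi_n(\mathcal X_0)\to\pi_n(\mathcal X)$ is isomorphic to $\mathrm{Aut}^{\mathrm{br}}(\mathcal B)$ for $n=1$, embeds in the group of abelian anyons for $n=2$, and vanishes for $n\ge3$.*

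Thus string-net phases have no families beyond those predicted in [AWH, Conjecture 1]. Except in degree one, we do not determine which anyon classes occur. We also do not classify the invertible factor $\chi$, and we do not treat chiral anyon theories.

### 1.3. Plan of the paper

Section 2 collects the analytic tools. Section 3 defines the anyon class. Section 4 constructs the circuit, and Section 5 turns it into a homotopy.

### Notation

- A large length $\ell$ is fixed only at the end of the proof. Regions are drawn in units of $\ell$ and may be translated arbitrarily.
- We write $x\approx y$ if the difference is *negligible*, meaning $O(\ell^{-N})$ for every $N$. The bound is uniform in translations, in parameters from compact sets, and in the unit vectors and contractions involved.
- $X^+$ is a neighborhood of $X$ of width $O(\sqrt\ell)$ lattice spacings.
- An automorphism acts on states by $\alpha\psi=\psi\circ\alpha^{-1}$.

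## 2. Analysis of string-net phases

### 2.1. Gapped Hamiltonians

We work on $\mathbb Z^2$ with uniformly bounded on-site dimension. The algebra of a region $X$ is $\mathcal A_X$. The group $G$ acts by on-site automorphisms $u_g$, with an invariant unit vector at each site.

An interaction $H=\sum_xH_x$ is *almost local* if its terms are uniformly bounded and, for every $\mu<1$, each $H_x$ is uniformly within $O(e^{-r^\mu})$ of the algebra of the $r$-ball about $x$. A *gapped Hamiltonian* is such an interaction together with a state $\psi$ satisfying, for some $\delta>0$,
$$\psi(a^*[H,a])\ge\delta\,\psi(a^*a)\qquad\text{for almost local $a$ with }\psi(a)=0.\tag{2.1}$$
It is symmetric if its terms and $\psi$ are invariant. Smooth families are those of [Kub, §2.3], with gap bounded below on compact sets. Stabilization means stacking with ancillas in an invariant product state, with their on-site Hamiltonian.

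A *locally generated automorphism* (LGA) is the endpoint of an evolution by a smooth time-dependent almost local interaction. We keep the generating path, multiply paths pointwise, and decompose generators into terms supported on rectangles. The truncation $\alpha^X$ is generated by the terms inside $X$. For bounded $X$ we also regard it as a local unitary. We use the following facts from [MO] and [Kub, §2].

**(A1)** Smooth families of LGAs act on smooth families of gapped Hamiltonians. By (2.1), Hamiltonians with a common gapped ground state form a convex set.

**(A2)** Along a smooth gapped path, $\psi_t=\alpha_t\psi_0$. Here $\alpha_t$ is the adiabatic LGA, which is defined from the interactions and a lower bound on the gap and is smooth in further parameters. In particular, the interactions and $\psi_0$ determine $\psi_t$. We call this *rigidity*.

**(A3)** For $a\in\mathcal A_Z$ and $d=\operatorname{dist}(Z,X^c)$, we have $\|\alpha(a)-\alpha^X(a)\|\le C|Z|e^{-\sqrt d}\|a\|$.

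### 2.2. The Levin–Wen model

Let $P_x$ be the commuting projectors of the Levin–Wen model, possibly stacked with ancillas. Let $\omega$ be the unique state in which all $P_x$ equal $1$. It is pure.

The projectors whose supports avoid a set $Z$ define the *code with holes $Z$*. Their infimum in a representation is denoted $P^Z$. Rectangles are always taken with sides and mutual distances larger than a constant of the model. We take $\mathcal B$ skeletal and write $d_b$ for quantum dimensions.

**Proposition 2.1** ([QW, JNPW] for (L1); [Kir, BK1, BK2] for the rest).

**(L1)** *If $K$ is a rectangle and $P$ is the product of the projectors within a fixed distance of $K$, then $PaP=\omega(a)P$ for $a\in\mathcal A_K$.*

**(L2)** *There is a fully faithful $*$-functor $b\mapsto\mathcal H(b)$ from $\mathcal B$ to representations of $\mathcal A$, with $\mathcal H(1)$ the vacuum representation. Put $\mathcal H_Z(b)=P^Z\mathcal H(b)$. For simple $b$ and rectangles $V$, the spaces $\mathcal H_V(b)$ are nonzero and finite dimensional, and their union is dense. Every irreducible representation with some $P^V\neq0$ is equivalent to some $\mathcal H(b)$.*

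**(L3)** *The algebra $\bigoplus_{b\text{ simple}}\operatorname{End}\mathcal H_V(b)$ is implemented by a $*$-homomorphism into the algebra of a fixed neighborhood of $V$.*

**(L4)** *For separated rectangles there is a unitary, natural in $b$,*
$$\mathcal H_{V_1\cup\dots\cup V_n}(b)\cong\bigoplus_{b_j\text{ simple}}\mathcal H_{V_1}(b_1)\otimes\dots\otimes\mathcal H_{V_n}(b_n)\otimes\operatorname{Hom}(b_1\otimes\dots\otimes b_n,b).$$
*The last factor has inner product $\operatorname{tr}(f^*f')/\prod_jd_{b_j}$. The algebra $\mathcal A_{V_j}$ and the operators of (L3) act on the $j$-th factor. Imposing further projectors near $V_j$ restricts that factor.*

**(L5)** *If $V_1$ is to the left of, above, or below $V_2$, the identity morphism in (L4) defines a product $\eta_1\boxtimes\eta_2\in\mathcal H(b_1\otimes b_2)$. It is natural in $b_1,b_2$, unchanged by enlarging the rectangles, and associative for rectangles ordered from left to right. If $V_1$ is above $V_2$, then $\eta_2\boxtimes\eta_1$ is the image of $\eta_1\boxtimes\eta_2$ under the braiding.*

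Statements (L2)–(L5) are the description of string-net spaces on punctured disks. The degrees of freedom in $V$ define an object $H_V$ of $\mathcal B$, and $\mathcal H_V(b)=\operatorname{Hom}(H_V,b)$. A vector is a string-net diagram with a $b$-line running from $V$ down to infinity.

**Remark 2.2.** Suppose holes $Z$ lie in a rectangle $D$, and further holes are rectangles separated from $D$. By (L4), a code vector restricts on $\mathcal A_D$ to a mixture of vector states from the spaces $\mathcal H_Z(b')$. An estimate near $Z$ that holds on all these spaces therefore remains true in the presence of the further holes. We call this the *restriction principle*.

### 2.3. Stability of the gap

Divide the lattice into large square blocks $B$ and put $q_B=1-\prod_{x\in B}P_x$. Fix $R\in\mathbb N$ and $0<c<1$. An almost local interaction $\sum_Bh_B$ is *$\varepsilon$-admissible* if
$$0\le h_B\le2,\qquad\omega(h_B)\le\varepsilon,\qquad h_B\ge c\,q_B-\varepsilon,$$
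and, for $n\ge R$, each $h_B$ is within $\varepsilon e^{-\sqrt n}$ of the algebra of the blocks at distance at most $n$ from $B$. This is a convex condition.

We use the following result [NSY, Theorems 2.8 and 2.9], which extends [BHM]. Suppose a bounded, finite-range, frustration-free interaction has a bulk gap, uniform finite-volume gaps and local topological order. Then small perturbations with stretched exponential decay have a gapped ground state, obtained from the original one by the adiabatic LGA. The threshold depends only on the constants in these hypotheses, not on the on-site dimension.

**Lemma 2.3.** *There are $\varepsilon_0,\delta>0$, depending only on $R$ and $c$, such that every $\varepsilon$-admissible $H$ with $\varepsilon\le\varepsilon_0$ has a ground state $\omega_H$ with gap $\delta$. This state is smooth along smooth families of admissible interactions. It is within $O(\sqrt\varepsilon)$ of $\omega$ on any bounded number of blocks. It equals $\omega$ whenever $\omega$ is a gapped ground state of $H$.*

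*Proof.* Let $N(B)$ consist of the $m$ blocks within distance $R+1$ of $B$, and let $P=\prod_{B'\in N(B)}(1-q_{B'})$. Let $h_B^\circ$ be the conditional expectation of $h_B$ onto the blocks within distance $R$. By (L1), $\|h^\circ_BP\|=O(\sqrt\varepsilon)$. Hence
$$\tilde h_B=(1-P)(h_B^\circ+3\varepsilon)(1-P)$$
is within $O(\sqrt\varepsilon)$ of $h_B$, and $\tilde h_B\ge c\,q_B$. Put
$$h^0_B=\tilde h_B-c\,q_B+\frac cm\sum_{B'\in N(B)}q_{B'}.$$
Then $H^0=\sum h_B^0=\sum\tilde h_B$, and $\frac cm(1-P)\le h_B^0\le4(1-P)$.

The finite-volume kernels of $H^0$ are therefore those of commuting projectors, and its finite-volume and bulk gaps are at least $c/m$. Local topological order follows from (L1). So [NSY] applies on the lattice of blocks to $H^0+t(H-H^0)$, $0\le t\le1$.

Define $\omega_H$ by the adiabatic LGA of this path. The path depends affinely on $H$, and the generator of this LGA is $O(\sqrt\varepsilon)$. This gives smoothness and closeness. The last claim follows from convexity and rigidity. ∎

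## 3. The anyon class

### 3.1. Lifts

Let $\mathcal K$ be the group of LGAs that fix $\omega$.

**Definition 3.1.** A *lift* of $k\in\mathcal K$ is a unitary braided autoequivalence $\Phi$, with tensorator $J$, together with natural unitaries $U:\mathcal H(b)\to\mathcal H(\Phi b)$ such that $Ua=k(a)U$ and
$$U(\eta_1\boxtimes\eta_2)\approx\mathcal H(J)(U\eta_1\boxtimes U\eta_2).\tag{3.1}$$
Here $\eta_j\in\mathcal H_{V_j}(b_j)$, the rectangles are positioned as in (L5), and $U\eta_j$ is projected onto $\mathcal H_{V_j^+}(\Phi b_j)$ before forming the product.

Lifts can be composed and inverted.

**Proposition 3.2.**

1. *Every $k\in\mathcal K$ has a lift. Two lifts differ by a unique unitary monoidal natural isomorphism.*
2. *A smooth family in $\mathcal K$ over a contractible manifold has a lift with $\Phi$ constant and $U$ strongly continuous.*
3. *After adding ancillas, every $\Phi$ occurs in a lift of some $k\in\mathcal K$.*

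*Proof.* (1) Let $\eta\in\mathcal H_V(b)$, and let $x$ be at distance $d$ from $V$. By (A3) and (L1), the expectation of $k^{-1}(1-P_x)$ in $\eta$ differs from $\omega(k^{-1}(1-P_x))=0$ by an amount decaying faster than any power of $d$. Sum over $x$ and apply (L2). We obtain a permutation $\Phi$ of the simple objects and unitaries $U$ implementing $k$, which extend linearly and naturally to all objects. The same estimate shows, for finite unions of rectangles $Z$, that
$$U\xi\approx P^{Z^+}U\xi\qquad(\xi\in\mathcal H_Z(b)).\tag{3.2}$$

Now let $b_1,b_2$ be simple and $\zeta=U(\eta_1\boxtimes\eta_2)$. Let $p_j$ implement, through (L3) for $V_j^+$, the rank-one projection onto $P^{V_j^+}U\eta_j$. Then
$$\langle\zeta,p_j\zeta\rangle\approx\langle\eta_j,k^{-1}(p_j)\eta_j\rangle\approx1.$$
By (3.2) and (L4), formula (3.1) holds for some morphism $J(V_1,V_2)$. The unitaries of (L3) act transitively on unit vectors, so one morphism works for all $\eta_1,\eta_2$.

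Nested pairs of rectangles give the same morphism up to a negligible error. A bounded number of shrinkings and enlargements carries any pair to a standard horizontal pair of the same scale, and from there to any nearby standard pair of twice the scale. The errors are summable over dyadic scales. Hence there is a limit $J$, independent of position, for which (3.1) holds.

For $e\in\operatorname{End}(b_1\otimes b_2)$, compare expectations on the two sides of (3.1):
$$\frac{\operatorname{tr}e}{d_{b_1}d_{b_2}}=\frac{\operatorname{tr}(J^*\Phi(e)J)}{d_{\Phi b_1}d_{\Phi b_2}}.$$
So $JJ^*$ is a positive scalar on each isotypic component, and $\Phi$ does not decrease any fusion multiplicity. Being a permutation, $\Phi$ preserves all multiplicities and hence all dimensions. The formula now shows that $J$ is unitary.

Applying (3.1) to three rectangles in a row gives associativity of $J$. Applying it to both products for a vertical pair gives compatibility with the braiding. Finally, the ratio of two lifts is an intertwiner, hence a natural isomorphism by (L2). It is monoidal by (3.1).

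(2) The rank-one projection argument, with $V^+$ arbitrarily large, shows that the state defined by $U(p)\eta$ is norm continuous in $p$. So the permutation is locally constant, and phases can locally be chosen to make $U(p)$ strongly continuous. Then $J(p)$ is continuous, being a uniform limit of continuous functions.

By Ocneanu rigidity [ENO05], the possible $J$ form finitely many orbits of the compact torus of phase changes. We can therefore make $J$ locally constant by a continuous change of phases. The remaining ambiguity is the finite group $\operatorname{Aut}_\otimes(\mathrm{id})$, so local lifts patch over a contractible base.

(3) This is the construction of [AWH, LVSV], which we recall. By [ENO10], $\Phi$ comes from an invertible bimodule category $\mathcal M$. It is unitary because it is built from a Q-system. Form the multifusion category $\mathcal D$ with diagonal entries $\mathcal C,\mathcal C$ and off-diagonal entries $\mathcal M,\mathcal M^{\mathrm{op}}$. Its string-net model has plaquettes of two colours, and ancillas let us regard our model as the part of colour one.

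Inserting the normalized regular $\mathcal M$-loop in a plaquette is a partial isometry from colour one to colour two. Extend it to a unitary, apply it to every plaquette, and relabel the colours on-site. This circuit fixes $\omega$. Away from the holes, the inserted loops pass under lines labelled by $Z(\mathcal D)$. The circuit thus respects morphisms and $\boxtimes$, and induces $Z(\mathcal C)\simeq Z(\mathcal D)\simeq Z(\mathcal C)$. This composite is $\Phi$. ∎

### 3.2. Localization

**Lemma 3.3.** *Let $U$ be a lift of $k$ whose functor is the identity.*

1. *There are unitaries $w_V\in\mathcal A_{V^+}$, called localizers, such that for separated rectangles $V_1,\dots,V_n$,*
$$U\xi\approx w_{V_1}\cdots w_{V_n}\xi\qquad(\xi\in\mathcal H_{V_1\cup\dots\cup V_n}(b)).$$
*Moreover $w_{V_j}a\xi\approx k(a)w_{V_j}\xi$ for $a\in\mathcal A_{V_j}$.*
2. *Let $U(p)$ be a continuous family of such lifts of a smooth family $k_p$. For each $\ell$ there is $\delta_\ell>0$, independent of translations, such that $U(p)\approx U(p')$ on $\mathcal H_V(b)$ whenever $\operatorname{dist}(p,p')<\delta_\ell$.*

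*Proof.* (1) By (3.2), $U$ is close on $\mathcal H_V(b)$ to an isometry into $\mathcal H_{V^+}(b)$. Extend these isometries to unitaries, and implement them by $w_V$ using (L3). The restriction principle gives the intertwining relation, both for $a\in\mathcal A_{V_j}$ and for the operators of (L3).

Let $\Delta$ be the restriction of $U-\prod_jw_{V_j}$ to the code. For a product $t$ of unitaries from (L3), we get $\Delta t\approx k(t)\Delta$. So $\Delta^*\Delta$ is close to its average over all $t$. That average acts only on the Hom factors in (L4). It therefore suffices to test $\Delta$ on the Hom factor over one product vector in each summand.

Choose squares $V_j^0\subset V_j$ with separated horizontal projections. The vectors $\mathcal H(f)(\eta_1\boxtimes\dots\boxtimes\eta_n)$, with the $\eta_j$ in these squares and ordered from left to right, provide such tests. On them we may replace $w_{V_j}$ by $w_{V_j^0}$, by the restriction principle. Repeated use of (3.1) then gives $\Delta\approx0$.

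(2) Choose $\delta_\ell$ so that $k_p^{\pm1}$ and $k_{p'}^{\pm1}$ agree to within $e^{-\ell}$ on every translate of $V^+$. The rank-one projection argument gives $U(p')\approx z_b(p')U(p)$ on $\mathcal H_V(b)$, with phases $z_b(p')$ continuous in $p'$.

Apply (3.1) to two squares inside $V$. It gives $z_{b_1}z_{b_2}\approx z_b$ whenever $b\subset b_1\otimes b_2$. The exact solutions of these equations form the finite group $\operatorname{Aut}_\otimes(\mathrm{id})$. Since $z(p)=1$, continuity forces $z(p')\approx1$. ∎

### 3.3. The cocycle of a symmetric family

Let $(H_p,\psi_p)$ be a symmetric family of type $\mathcal C$. After stabilization, (A2) gives a finite good cover $\{M_i\}$ of $M$ and smooth families of LGAs $\alpha_i$ with $\alpha_i(p)\omega=\psi_p$.

A *label* is a pair $\lambda=(i,g)$. Put $\alpha_\lambda=u_g\alpha_i$. The group $G$ acts freely on labels. The transition maps $\kappa_{\lambda\mu}=\alpha_\lambda^{-1}\alpha_\mu$ lie in $\mathcal K$ and depend only on the orbit of $(\lambda,\mu)$. For each orbit, choose a continuous lift $A_{\lambda\mu}$ with constant functor $\Phi_{\lambda\mu}$. Proposition 3.2 gives constant monoidal isomorphisms $\theta_{\lambda\mu\nu}$ such that
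$$A_{\lambda\nu}=\mathcal H(\theta_{\lambda\mu\nu})A_{\lambda\mu}A_{\mu\nu}.$$
Associativity makes $(\Phi,\theta)$ a $G$-invariant Čech cocycle with values in $\mathcal G$.

**Definition 3.4.** The *anyon class* is the cohomology class of this cocycle. We identify such classes with $[M\times BG,B\mathcal G]$ in the usual way [BS]. For $M=\mathrm{pt}$, the cocycle is an action of $G$ on $\mathcal B$, and its class is the equivalence class of that action.

**Lemma 3.5.** *The anyon class is invariant under $\simeq$ and under stacking with a symmetric family in the trivial phase.*

*Proof.* Changing the $\alpha_i$ or the lifts changes the cocycle by a coboundary. A homotopy gives a cocycle on $M\times[0,1]$. The transition maps of a family in the trivial phase act only on ancillas and fix their product state. Their vacuum-preserving implementers are lifts with identity functor, and they compose exactly. ∎

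Now let $(H',\varphi)$ have the same anyon class as $(H,\psi)$. Stabilize so that both families have the same on-site spaces and the same $G$-action. Denote the data of $H'$ by $\beta_\lambda,\kappa'_{\lambda\mu},A'_{\lambda\mu}$.

On a common good cover, the two cocycles differ by a coboundary. Absorb its autoequivalences into the $\beta_i$ by Proposition 3.2(3), and its natural isomorphisms into the lifts. **From now on the two cocycles are equal.** Put
$$\gamma_\lambda=\beta_\lambda\alpha_\lambda^{-1},\qquad\text{so that}\quad\gamma_\lambda\psi=\varphi,\quad\gamma_{g\lambda}=u_g\gamma_\lambda u_g^{-1}.$$
We choose the generating paths of the $\gamma_\lambda$ equivariantly.

Working *in the frame $\nu$* means identifying $\psi$ with $\omega$ by $\alpha_\nu$, and $\varphi$ with $\omega$ by $\beta_\nu$. Then $\gamma_\lambda$ becomes $k^\nu_\lambda=\kappa'_{\nu\lambda}\kappa_{\nu\lambda}^{-1}$. It has the lift $U^\nu_\lambda=A'_{\nu\lambda}A_{\nu\lambda}^{-1}$, whose functor is the identity. Equality of the $\theta$'s and naturality give
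$$U^\nu_\mu=A'_{\nu\lambda}\,U^\lambda_\mu\,A_{\nu\lambda}^{-1},\qquad U^\lambda_\lambda=1.\tag{3.3}$$

## 4. Adiabatic interpolation with anyons

Throughout this section, $w_V$ denotes a localizer of the *inverse* of the lift in question.

### 4.1. Gluing

Given a code and a rectangle $T$, let $\mathfrak N(T)$ be the algebra of operators in $\mathcal A_T$ that commute with every projector of the code.

**Lemma 4.1.** *Let $Z_1\subset Z_2$ be holes and $P_j=P^{Z_j}$. Let $T_1,\dots,T_m$ be disjoint rectangles and $Y$ a bounded region. Suppose that every projector of the code with holes $Z_1$ that meets $Y\cap T_j$ is supported in $T_j$. Suppose also that $Y\setminus\bigcup T_j$ is a disjoint union of regions $Y_1,\dots,Y_n\subset Z_2$. Let $\Lambda:\mathcal H(b)\to\mathcal H(b)\otimes E$ be an isometry such that*

(i) *$P_1\Lambda^*t\Lambda P_1\approx tP_1$ for unitaries $t\in\mathfrak N(T_j)$, defined by the code with holes $Z_1$;*

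(ii) *$y\Lambda P_2\approx\Lambda yP_2$ for unitaries $y\in\mathcal A_{Y_j}$.*

*Then $P_1\Lambda^*a\Lambda P_1\approx P_1aP_1$ for all $a\in\mathcal A_Y$.*

*Proof.* Expanding the norm in (i) gives $t\Lambda P_1\approx\Lambda tP_1$. Average $t^*\Lambda t$ over products of such $t$. This changes $\Lambda P_1$ negligibly. It preserves (ii), because $t$ commutes with $y$ and with $P_2$. Next average over products of the $y$.

We obtain a contraction $\bar\Lambda$ with $\bar\Lambda P_1\approx\Lambda P_1$ that commutes exactly with
$$\mathfrak D=\bigotimes_j\mathfrak N(T_j)\otimes\bigotimes_j\mathcal A_{Y_j}.$$
Since $\bar\Lambda^*\bar\Lambda P_1\approx P_1$, the conclusion holds for $a\in\mathfrak D$.

Let $Q$ be the product of the code projectors meeting some $Y\cap T_j$. Then $Q\in\mathfrak D$, so $Q\Lambda P_1\approx\Lambda P_1$. Moreover $QaQ\in\mathfrak D$ for every $a\in\mathcal A_Y$. The claim follows. ∎

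### 4.2. Opening a wall

Use coordinates $(x_1,x_2)$, with the wall on $x_1=0$, and put
$$V_0=[-5,-1]\times[-2,2],\qquad V_1=[1,5]\times[-2,2],\qquad V_2=[7,9]\times[-2,2],$$
$$T_0=[-2,2]\times[-1,1],\qquad T=[-5,5]\times[-\tfrac78,\tfrac78],\qquad X=(2,8]\times[-1,1],$$
$$N=T_0\cup([-1,6]\times[-3,3]),\qquad\Sigma=([-2,8]\times[-3,3])\setminus X.$$
The part of $\Sigma$ with $|x_2|\le1$ is exactly $T_0$.

Let $k\in\mathcal K$ have a lift with identity functor. Let $W$ be an LGA that, away from the wall and up to negligible errors, equals the identity on the left and $k$ on the right. Only a bounded region matters, so by (A3) we replace $W$ by a local unitary.

**Lemma 4.2.** *There is an isometry $v$ acting on $\Sigma$, with an extra output register whose dimension depends only on $\ell$, such that*
$$\langle vWw_{V_1}\xi,\ a\,vWw_{V_1}\xi\rangle\approx\langle\xi,a\xi\rangle\qquad(a\in\mathcal A_T,\ \xi\in\mathcal H_{V_0\cup V_1}(b)).\tag{4.1}$$

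*Proof.* Use the code with holes $V_0\cup V_1\cup V_2$ and its projection $P$. Put $L=Ww_{V_1}w_{V_2}$ and $I=[1,9]\times[-2,2]$. Lemma 3.3 gives $LP\approx Ww_IP$. Since $W$ acts as $k$ on $I^+$, it also gives
$$yLP\approx LyP\quad\text{for $y\in\mathcal A_I$ commuting with }P.\tag{4.2}$$
The same relation holds for $y\in\mathcal A_{V_0}$, where $W$ acts trivially.

For $t\in\mathfrak N(T_0)$, the operator $LtL^*$ approximately commutes with the complement of $N$. In $\{x_1\le-1\}\setminus T_0$ this holds because $W$ acts trivially there. Elsewhere it follows from (A3). Hence the conditional expectation $z(t)$ of $LtL^*$ onto $\mathcal A_N$ satisfies $z(t)L\approx Lt$.

We next remove $X$ from the support of $z(t)$. Let $Q$ be the product of the code projectors meeting $X$. They all lie between $V_1$ and $V_2$. The algebra $\mathfrak M$ generated by $Q\mathcal A_XQ$ is supported in $I$, and it commutes with $P$ and with $\mathfrak N(T_0)$. Average over its unitary group:
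$$n(t)=\int m\,z(t)\,m^*\,dm.$$
By (4.2), $n(t)LP\approx LtP$ and $QLP\approx LP$.

For an operator $n=QnQ$ commuting with $\mathfrak M$, define $n'$ by
$$n'\sum_ja_j\xi_j=\sum_ja_jn\xi_j\qquad(a_j\in\mathcal A_X,\ \xi_j=Q\xi_j),$$
and by zero on the orthogonal complement of these vectors. This is well defined and bounded by $\|n\|$, because $n$ commutes with the positive matrix $(Qa_i^*a_jQ)_{ij}$. The map $n\mapsto n'$ is a $*$-homomorphism. Moreover $n'Q=n$, and $n'$ commutes with $\mathcal A_X$.

Thus $\mathcal E(t)=n(t)'$ is a completely positive contraction $\mathfrak N(T_0)\to\mathcal A_\Sigma$ with
$$\mathcal E(t)LP\approx LtP.$$
Adding a state times $1-\mathcal E(1)$ makes it unital and preserves this estimate.

Every representation of $\mathfrak N(T_0)$ embeds in a multiple of its defining representation. Stinespring's theorem therefore gives an isometry $v$ on $\Sigma$, with an extra register, such that $v^*tv=\mathcal E(t)$.

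Apply Lemma 4.1 to $\Lambda=vL$, with $Y=T$, the rectangle $T_0$, and $P_1=P_2=P$. Condition (i) has just been proved. Condition (ii) follows from (4.2) and its analogue for $V_0$, since $\Sigma$ does not meet $T\setminus T_0$. Finally, $w_{V_2}\xi\approx\xi$ when $\xi$ has no excitation in $V_2$. ∎

### 4.3. The circuit

Tile the plane by *cells* of side $40$. Their centres are the vertices of a square grid, whose edges and faces we also use. Each edge crosses one cell boundary at its midpoint.

Choose smooth functions $\rho_i$, compactly supported in $M_i$, with $\sum\rho_i^2=1$. Put $\rho_{(i,g)}=\rho_i/\sqrt{|G|}$. We apply three layers of isometries, each of which adds ancilla registers.

*Vertices.* In each cell apply $\sum_\lambda\rho_\lambda(p)\,|\lambda\rangle\otimes\gamma_\lambda(p)^{\mathrm{cell}}$. The group $G$ permutes the basis of the new register. Later gates use the labels only as controls.

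For fixed labels, let $W$ denote the automorphism applied by this layer, written in a frame $\nu$. Inside a cell with label $\lambda$, it acts as $k^\nu_\lambda$.

*Edges.* Consider an edge with labels $\lambda$ on the left and $\mu$ on the right. Vertical edges are treated by rotating the picture. In the frame $\lambda$, Lemma 4.2 with $k=k^\lambda_\mu$ provides an isometry $v$ for each $p$.

By Lemma 3.3(2), this $v$ satisfies (4.1) throughout a neighborhood of $p$ whose size does not depend on the edge. Choose a partition of unity $\sum\zeta_n^2=1$ that fine, and use
$$v(p)=\sum_n\zeta_n(p)\,v_n\otimes|n\rangle.$$
This isometry satisfies (4.1), and it is smooth uniformly in the edge. Conjugating by the truncation of $\beta_\lambda(p)$ to $[-10,10]\times[-5,5]$ gives the physical gate.

When $\lambda=\mu$, we make a particular choice. The generator of $W$ is then negligible away from the wall. We take $v$ to be the inverse of the truncation of $W$ to $[-1,1]\times[-3,3]$, which satisfies (4.1) with $w=1$.

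*Faces.* Let $K$ be a face shrunk by $\frac14$. By (L1) and the Knill–Laflamme theorem [KL], erasure of $K$ can be corrected on $K^+$. So there is an isometry $r$ on $K^+$, with an extra register, such that
$$r^*ar\in\mathcal A_{K^c},\qquad\omega(r^*ar)=\omega(a).$$
Use this gate in the frame $\nu$ given by the label of the lower left corner. That is, conjugate it by the truncation of $\beta_\nu(p)$ to the face shrunk by $\frac18$.

We make the edge and face choices for one tuple of labels in each $G$-orbit and extend them by conjugation with $u_g$. Their extra registers carry the trivial action. All gates are then exactly equivariant.

To obtain unitaries, give each gate a flag qubit which it changes from $0$ to $1$. The gate becomes a partial isometry $V$ with orthogonal initial and final spaces. The path $\exp\frac{\pi s}2(V-V^*)$ consists of invariant unitaries and ends at an extension of $V$. For each tuple of labels, a cutoff in the exponent extends this path smoothly to the parameters at which the tuple does not occur. Label registers start in an additional invariant vector.

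We obtain a smooth family of symmetric circuits $C_p$, joined to the identity through such families. The depth is bounded independently of $\ell$, and the gates have diameter $O(\ell)$.

**Proposition 4.3.** *On system observables in any region of diameter $O(\ell)$, the state $\Psi_p=C_p(\psi_p\otimes0)$ satisfies $\Psi_p\approx\varphi_p$.*

*Proof.* The system marginal is a mixture over label configurations, so we fix one. Fix also a face, and work in its frame $\nu$. Let $w^\lambda$ be the localizers of $(U^\nu_\lambda)^{-1}$.

*Step 1: change of frame.* At an edge with labels $\lambda,\mu$, put
$$V_0'=[-4,-2]\times[-\tfrac32,\tfrac32],\qquad V_1'=[2,4]\times[-\tfrac32,\tfrac32],\qquad T'=[-3,3]\times[-\tfrac34,\tfrac34].$$
Let $\xi\in\mathcal H_{V_0'\cup V_1'}(b)$. By (3.2), we can apply (4.1) in the frame $\lambda$ to $(A'_{\nu\lambda})^{-1}\xi$. In the frame $\nu$, the corresponding input vector is
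$$A_{\nu\lambda}w_{V_1}(A'_{\nu\lambda})^{-1}\xi=\kappa_{\nu\lambda}(w_{V_1})(U^\nu_\lambda)^{-1}\xi\approx\kappa_{\nu\lambda}(w_{V_1})\,w^\lambda_{V_1'}w^\lambda_{V_0'}\xi.$$
On $\mathcal H_{V_1'}(b')$, equation (3.3) gives $\kappa_{\nu\lambda}(w_{V_1})w^\lambda_{V_1'}\approx(U^\nu_\mu)^{-1}\approx w^\mu_{V_1'}$. By the restriction principle, the input vector is approximately $w^\lambda_{V_0'}w^\mu_{V_1'}\xi$. Therefore
$$\text{the edge gate applied to }W\,w^\lambda_{V_0'}w^\mu_{V_1'}\xi\text{ approximately agrees with $\xi$ on }T'.\tag{4.3}$$
In this frame the edge gate is approximately supported in $\Sigma^+$.

*Step 2: the boundary of the face.* Let $Y$ be the $\frac12$-neighborhood of the boundary of the face. Let $Z_1$ consist of the eight holes $V_0',V_1'$ on its four edges. Let $Z_2$ consist of the four corner cells, each shrunk by $1$. Call these squares $I_j$, with labels $\lambda_j$. Put
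$$L=W\prod_jw^{\lambda_j}_{I_j},$$
and let $\Lambda$ be $L$ followed by the four edge gates.

On the code with holes $Z_1$, Lemma 3.3 and the restriction principle allow us to replace each $w_{I_j}^{\lambda_j}$ by the product of the two small localizers inside $I_j$. So (4.3) gives condition (i) of Lemma 4.1 for the four rectangles $T'$.

The rest of $Y$ consists of four regions, one in each $I_j$. Operators on these regions approximately commute with the edge gates. As in (4.2), they also approximately commute with $L$ on the code with holes $Z_2$. This is condition (ii).

Apply Lemma 4.1 to the vacuum vector, which the localizers approximately fix. We conclude that after the second layer the state is approximately $\omega$ on $Y$.

*Step 3: recovery.* Let $a$ be supported in $\{x\}^+$ for a point $x$ of the closed face. The gates of other faces approximately commute with $a$. The operator $r^*ar$ is supported in $Y$, and it has vacuum expectation $\omega(a)$. Hence $\Psi_p\approx\varphi_p$ on $\{x\}^+$, and this statement does not depend on the frame.

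In any frame, every $P_x$ now has expectation approximately $1$. Summing over $O(\ell^2)$ sites and using (L1) proves the proposition. ∎

## 5. Splitting off the invertible factor

### 5.1. From the circuit to a homotopy

**Proposition 5.1.** *For large $\ell$ there is a smooth symmetric gapped family $\chi$ on the ancillas such that $H\simeq H'\boxtimes\chi$.*

*Proof.* Take the cells as blocks, and let $q_B$ include the projectors of the new ancillas. Put $\Gamma_\lambda=C_p\circ\alpha_\lambda$ and
$$\sigma_B=\sum_\lambda\rho_\lambda^2\,\Gamma_\lambda(q_B),\qquad\tau_B=\sum_\lambda\rho_\lambda^2\,\beta_\lambda(1-P_{N(B)}).$$
Here $N(B)$ is a square of a fixed number of blocks, containing the approximate support of $\sigma_B$ in its interior. The operator $P_{N(B)}$ is the product of the system projectors in this square.

These terms are symmetric and smooth on all of $M$. By (A1), $\sum\sigma_B$ with the state $\Psi_p$ is stably homotopic to $H$. Likewise, $\sum\tau_B$ with the state $\varphi_p$ is homotopic to $H'$.

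Following [Kub, §2.4], let $\Theta=\varphi_p\otimes\mathrm{id}$ be partial evaluation onto the ancillas. Consider
$$h_B(s)=(1-s)\sigma_B+s\,(\tau_B+\Theta\sigma_B),\qquad0\le s\le1.\tag{5.1}$$

Fix $p$ and a label $\lambda$ with $\rho_\lambda^2\ge c_0$, where $c_0^{-1}$ is the number of labels. Put $P=\beta_\lambda(P_{N(B)})$. By (L1), $P\sigma_BP\approx(\Theta\sigma_B)P$. Hence, up to negligible errors,
$$c_0\Gamma_\lambda(q_B)\le\sigma_B\le2P\sigma_BP+2(1-P)\le2\,\Theta\sigma_B+2c_0^{-1}\tau_B.\tag{5.2}$$
Proposition 4.3 gives $\Psi_p(\tau_B)\approx0$. It also gives
$$\Psi_p(\Theta\sigma_B)\approx\Psi_p(P\sigma_BP)\approx\Psi_p(\sigma_B)=0.$$
Thus, after applying $\Gamma_\lambda^{-1}$, the path (5.1) is $\varepsilon$-admissible. The constants $R,c$ do not depend on $\ell$, and $\varepsilon$ is negligible. We fix $\ell$ so large that Lemma 2.3 applies, here and in Lemma 5.2 below.

The lemma provides a path of gapped ground states starting at $\Psi_p$. By (A2), this path is the adiabatic transport of $\Psi_p$ along (5.1). It is therefore independent of $\lambda$, symmetric, and smooth in $(p,s)$. Call its endpoint $\Psi'_p$.

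At $s=1$ the system and the ancillas do not interact. Evolving the system alone preserves the Hamiltonian, so it fixes $\Psi_p'$ by rigidity. For a system observable $a$ and an ancilla observable $a'$, the correlation $\Psi'_p(a'a(t))$ is then independent of time. By (2.1), its time average is $\Psi'_p(a')\Psi'_p(a)$. Thus $\Psi'_p=\varphi'_p\otimes\chi_p$, and both factors are gapped.

It remains to show that $\varphi'_p=\varphi_p$. At fixed $p$, deform $\tau_B$ linearly to $\beta_\lambda(1-P_{N(B)})$. The deformation is admissible by (5.2), and its ground states are products by the preceding argument.

At the endpoint, every $\beta_\lambda(P_x)$ is conserved, so its variance vanishes by (2.1). Its expectation is close to $1$ by Lemma 2.3, and hence equals $1$. The system factor at the endpoint is therefore $\varphi_p$. This state is a gapped ground state along the entire deformation, so rigidity gives $\varphi'_p=\varphi_p$. ∎

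**Lemma 5.2.** *Each $\chi_p$ is in the trivial phase when the symmetry is forgotten.*

*Proof.* Fix $p$. Deform the amplitudes in the vertex gates until a single label $\lambda$ remains, leaving the weights in $\sigma_B$ and $\tau_B$ unchanged. Propositions 4.3 and 5.1 apply along this deformation and give a gapped path starting at $\chi_p$.

At its end, work in the frame $\lambda$. Our choice of gates for equal labels cancels $W$ near all edges of the grid. The first two layers therefore act, up to negligible local errors, as a product of unitaries supported in the shrunk faces $K$.

For each such unitary, recovery returns the system to the pure state $\omega$. It thus leaves its register in a pure state. Hence $\Psi_p$ is locally close to $\varphi_p\otimes\chi^0$, where $\chi^0$ is a product of pure states of the registers.

Let $E_B$ be one minus the projection onto $\chi^0$ on the registers near $N(B)$. With $\hat P=P(1-E_B)$, we have $\hat P\sigma_B\hat P\approx0$. As in (5.2), it follows that $\sigma_B\le2c_0^{-1}\tau_B+2E_B$ up to a negligible error. Also $\Psi_p(E_B)\approx0$.

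The linear deformation from $\tau_B+\Theta\sigma_B$ to $\tau_B+E_B$ is therefore admissible. Its ground states are products between system and ancillas. The conservation argument identifies the final ancilla state with $\chi^0$, which is in the trivial phase. ∎

### 5.2. Proofs of the main theorems

*Proof of Theorems 1 and 2.* One implication is Lemma 3.5. The other is Proposition 5.1 together with Lemma 5.2.

For invertibility, apply the result with $\mathcal C=\mathrm{Vec}$ to the trivial family and $\chi$. All anyon classes agree in this case. We obtain a symmetric family $\chi'$ such that $\chi\boxtimes\chi'$ is stably homotopic to the trivial family. ∎

*Proof of Theorem 3.* Take $G$ trivial and $M=S^n$. Choosing the identity frame at the base point refines the anyon class to a homomorphism $\pi_n(\mathcal X)\to\pi_n(B\mathcal G)$. The target is $\mathrm{Aut}^{\mathrm{br}}(\mathcal B)$ for $n=1$, and zero for $n\ge3$. For $n=2$ it is $\operatorname{Aut}_\otimes(\mathrm{id})$, which is the group of abelian anyons because $\mathcal B$ is modular.

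By Lemma 3.5, the image of $\pi_n(\mathcal X_0)$ lies in the kernel. Conversely, Theorem 2 shows that an element of the kernel is freely homotopic to the Levin–Wen Hamiltonian stacked with a family in $\mathcal X_0$. It thus lies in the image of $\pi_n(\mathcal X_0)$ up to the action of $\pi_1(\mathcal X)$. That action fixes the image, because a loop and a family on separate ancillas can be varied independently. So the kernel equals the image.

For $n=1$, take $k\in\mathcal K$ from Proposition 3.2(3). Transport the Levin–Wen Hamiltonian along the generating path of $k$, and return linearly using (A1). These loops realize every autoequivalence. ∎
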